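\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\def\tr{\operatorname{tr}}

\begin{document}

\title[Order reduction and Payne's conjecture]{Order reduction and Payne's conjecture on buckling and membrane eigenvalues}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In 1955, Payne conjectured that the $k$-th buckling eigenvalue of a clamped plate is at least the $(k+1)$-th eigenvalue of the fixed membrane of the same shape, and he proved this for $k=1$. We prove the inequality for every odd $k$ on every bounded open subset of the plane. The fourth order problem is reduced to a second order one, and a failure of the inequality is shown to force a decomposition of $H^1_0$ which cannot exist for odd $k$. The method also gives all odd $k$ for three dimensional sets with an orientation reversing symmetry, and all $k$ for circular domains in $\mathbb{C}^n$. Even indices on general planar sets remain open. Finally, we prove in all dimensions $d\geqslant2$ the conjectured inequality between the $(k+d+1)$-th eigenvalue of the free plate and the $k$-th eigenvalue of the clamped plate.
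\end{abstract}

\maketitle

\section{Introduction}

The comparison of fourth order and second order eigenvalue problems on one domain is a classical subject in the theory of plates. Let $\Omega\subset\mathbb{R}^d$, $d\geqslant 2$, be a bounded open set. Denote by $\lambda_1\leqslant\lambda_2\leqslant\cdots$ the eigenvalues of the membrane problem
$$
-\Delta\phi=\lambda\phi,\qquad \phi\in H^1_0(\Omega),
$$
and by $\Lambda_1\leqslant\Lambda_2\leqslant\cdots$ those of the buckling problem
$$
\Delta^2u=-\Lambda\Delta u,\qquad u\in H^2_0(\Omega).
$$
Payne \cite{Payne} proved $\lambda_2\leqslant\Lambda_1$ in the plane and conjectured that
\begin{equation}\label{eq:payne}
\lambda_{k+1}\leqslant\Lambda_k\qquad\text{for every } k\geqslant1.
\end{equation}

The paper \cite{Payne} also compares Dirichlet and Neumann eigenvalues of the Laplacian. That question was settled by Friedlander \cite{Friedlander91}, and a short proof was found by Filonov \cite{Filonov}. Less is known about \eqref{eq:payne}, which is discussed in \cite{Friedlander04}. The unshifted inequality $\lambda_k<\Lambda_k$ holds for all $k$; see \cite{Kelliher,Liu}, and \cite{AGMT} for the relation with the Krein Laplacian. To our knowledge, \eqref{eq:payne} has not been established on general domains for any $k\geqslant2$. Payne's trial functions are combinations of the first buckling eigenfunction and its derivatives. Their coefficients can enforce one orthogonality condition, whereas $k$ conditions are needed in general.

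Our approach shares the general idea of order reduction with the framework of Zhang \cite{Zhang}. There a second order Sobolev space is described by two first order spaces $R$, $S$ and an operator $B$. After the addition of ``mute'' terms, which vanish on the original space, the fourth order form becomes a second order form in $Bu$. The reduced problem is governed by a stable decomposition of the space $BR+S$, and its discretisation by a projected, finite dimensional analogue of that decomposition.

Here we choose $B$ so that the reduced form is exactly the membrane form, and take the span of the first $k$ buckling eigenfunctions as the finite dimensional space. If \eqref{eq:payne} failed, a projected decomposition would hold on this space. We then show that it cannot hold. In this way \eqref{eq:payne} is proved in the following cases.
\begin{enumerate}
\item $d=2$, $\Omega$ is any bounded open set, and $k$ is odd (Theorem \ref{thm:plane}).
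\item $d=3$, $\Omega$ has an orientation reversing symmetry, for instance a mirror plane, and $k$ is odd (Theorem \ref{thm:three}).
\item $\Omega$ is invariant under a finite orthogonal group acting freely on the unit sphere, and $k$ is not a multiple of the order of the group. For circular domains in $\mathbb{C}^n$, all $k$ are covered (Theorem \ref{thm:group}).
\end{enumerate}
The first item is the main result. Particular cases of the other two, such as balls or centrally symmetric sets, may be known. We do not settle \eqref{eq:payne} for even $k$ on a general planar set, and Remark \ref{rem:even} explains why that case needs a further idea.

A related argument settles a second comparison problem. Let $\Gamma_k$ and $\mu_k$ be the vibration eigenvalues of the clamped and of the free plate. Provenzano \cite{Provenzano} proved $\mu_{k+2}<\Gamma_k$ and conjectured $\mu_{k+d+1}\leqslant\Gamma_k$. Lotoreichik \cite{Lotoreichik} proved $\mu_{k+d}\leqslant\Gamma_k$, and obtained the conjectured inequality under symmetry assumptions. We prove it on all bounded Lipschitz domains (Theorem \ref{thm:free}).

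Section \ref{sec:abs} contains the order reduction. It is applied to planar sets in Section \ref{sec:plane} and to symmetric sets in Section \ref{sec:sym}. Section \ref{sec:free} treats the free plate, and Section \ref{sec:con} collects some closing remarks.

Functions are complex valued, except in Section \ref{sec:free}. We write $(\cdot,\cdot)$ and $\|\cdot\|$ for the inner product and norm of $L^2(\Omega)$. The space $H^m_0=H^m_0(\Omega)$ is the closure of $C_c^\infty(\Omega)$ in $H^m$, and its elements are extended by zero to $\mathbb{R}^d$. For a finite dimensional space $U$ and a function space $X$, the $U$-valued functions with components in $X$ form the space $X\otimes U$. Eigenvalues are repeated according to multiplicity. They are given by
$$
\lambda_k=\min_{\substack{X\subset H^1_0\\ \dim X=k}}\ \max_{0\neq\phi\in X}\frac{\|\nabla\phi\|^2}{\|\phi\|^2},
\qquad
\Lambda_k=\min_{\substack{X\subset H^2_0\\ \dim X=k}}\ \max_{0\neq u\in X}\frac{\|\Delta u\|^2}{\|\nabla u\|^2}.
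$$
No regularity of $\partial\Omega$ is needed for this, since the embeddings $H^2_0\subset H^1_0\subset L^2(\Omega)$ are compact.

\section{Order reduction of the buckling problem}\label{sec:abs}

For $t>0$, define the Hermitian forms
\begin{align*}
q_t(\phi,\psi)&:=(\nabla\phi,\nabla\psi)-t(\phi,\psi),&&\phi,\psi\in H^1_0,\\
b_t(u,v)&:=(\Delta u,\Delta v)-t(\nabla u,\nabla v),&&u,v\in H^2_0.
\end{align*}
We abbreviate $q_t(\phi):=q_t(\phi,\phi)$ and $b_t(u):=b_t(u,u)$. On vector valued functions, the forms are summed over the components in an orthonormal basis. By the min-max formula, if $q_t\leqslant0$ on a subspace of dimension $n$, then $\lambda_n\leqslant t$. If $q_t$ is negative definite on that subspace, then $\lambda_n<t$.

\subsection{Reducing operators}

\begin{definition}
Let $U$ and $U'$ be complex inner product spaces of the same finite dimension. Given linear maps $B_1,\dots,B_d:U\to U'$, put $B(\xi):=\sum_j\xi_jB_j$. The operator $B=\sum_jB_j\partial_j$ is called \textbf{reducing} if
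$$
B(\xi)^*B(\xi)=|\xi|^2I\qquad\forall\,\xi\in\mathbb{R}^d.
$$
\end{definition}

\begin{example}\label{ex:B}
Three reducing operators will be used.
\begin{enumerate}
\item For $d=2$, take $U=U'=\mathbb{C}$ and $B=\partial_1+i\partial_2$.
\item For any $d$, let $U$ and $U'$ be the even and odd parts of the exterior algebra of $\mathbb{C}^d$, and let $B(\xi)=\xi\wedge\cdot+\iota_\xi$, where $\iota_\xi$ is contraction with $\xi$. On the whole exterior algebra this map is Hermitian with square $|\xi|^2I$.
\item For $d=3$, take $U=U'=\mathbb{C}^2$ and $B_j=\sigma_j$, the Pauli matrices.
\end{enumerate}
\end{example}

\begin{lemma}\label{lem:red}
Let $t>0$.
\begin{enumerate}
\item A reducing operator $B$ maps $H^2_0\otimes U$ injectively into $H^1_0\otimes U'$, and $q_t(Bu)=b_t(u)$.
\item For $0\neq u\in H^2_0$, we have $b_t(u)-t\,q_t(u)=\|\Delta u+tu\|^2>0$.
\item For $u,v\in H^2_0$, we have $q_t(\partial_ju,v)=-q_t(u,\partial_jv)$.
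\end{enumerate}
\end{lemma}

\begin{proof}
The derivatives of a function in $H^2_0$ belong to $H^1_0$. By Plancherel's theorem,
$$
q_t(\phi,\psi)=\int_{\mathbb{R}^d}(|\xi|^2-t)\,\hat\phi\cdot\overline{\hat\psi}\,d\xi,\qquad
b_t(u)=\int_{\mathbb{R}^d}|\xi|^2(|\xi|^2-t)\,|\hat u|^2\,d\xi.
$$
The first item follows from $|\widehat{Bu}(\xi)|=|\xi|\,|\hat u(\xi)|$. For the second,
$$
b_t(u)-t\,q_t(u)=\int_{\mathbb{R}^d}(|\xi|^2-t)^2|\hat u|^2\,d\xi=\|\Delta u+tu\|^2,
$$
and the integral is positive because a sphere has measure zero. The third item holds because the symbol $i\xi_j$ is purely imaginary.
\end{proof}

\begin{remark}
In the notation of \cite{Zhang}, the triple here is $\{H^1_0\otimes U,\,H^1_0\otimes U',\,B\}$. For Example \ref{ex:B}(1), $|Bu|^2$ is the sum of the squared divergence and the squared curl of the field $(\operatorname{Re}u,-\operatorname{Im}u)$. Thus $\|Bu\|=\|\nabla u\|$ is the identity which underlies the mute terms of \cite{Zhang}. Unlike the gradient, a reducing operator does not increase the number of components. The dimension count below depends on this.
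\end{remark}

\subsection{A decomposition of $H^1_0$}

Fix $k\geqslant1$, and from now on put
$$
t:=\Lambda_k,\qquad q:=q_t,\qquad b:=b_t.
$$
Let $E\subset H^2_0$ be the complex span of the first $k$ buckling eigenfunctions, which we choose to be real. Then $b\leqslant0$ on $E$. Define
$$
E^\circ:=\{\phi\in H^1_0:\ q(\phi,v)=0\ \ \forall\,v\in E\}.
$$

\begin{lemma}\label{lem:dec}
The form $-q$ is an inner product on $E$, and $H^1_0=E\oplus E^\circ$. Moreover, $\lambda_k<\Lambda_k$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:red}(2), $t\,q(u)<b(u)\leqslant0$ for $0\neq u\in E$. This gives the first and the last assertion. Choose a real basis $u_1,\dots,u_k$ of $E$ with $q(u_a,u_c)=-\delta_{ac}$. Then
\begin{equation}\label{eq:Pi}
\Pi\phi:=-\sum_{a=1}^kq(\phi,u_a)\,u_a
\end{equation}
is a projection of $H^1_0$ onto $E$ with kernel $E^\circ$.
\end{proof}

Define $K_j:=\Pi\partial_j|_E:E\to E$. For a reducing operator $B$, the projected operator is
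$$
M_B:=\Pi B=\sum_{j=1}^dK_j\otimes B_j:\ E\otimes U\to E\otimes U'.
$$
The two spaces have equal dimension. Hence $M_B$ is invertible if and only if
\begin{equation}\label{eq:dec}
H^1_0\otimes U'=B(E\otimes U)\oplus(E^\circ\otimes U').
\end{equation}
The next theorem says that a failure of Payne's inequality forces \eqref{eq:dec} for every reducing operator.

\begin{theorem}\label{thm:abs}
Suppose that $M_B$ is singular for some reducing operator $B$. Then $\lambda_{k+1}\leqslant\Lambda_k$. If equality holds, then $B(\Delta u+\Lambda_ku)=0$ in $\Omega$ for every $u\in\ker M_B$.
\end{theorem}

\begin{proof}
Take $0\neq u\in\ker M_B$, and let $\phi_1,\dots,\phi_n$ be the components of $Bu$ in an orthonormal basis of $U'$. They all belong to $E^\circ$. By Lemma \ref{lem:red}(1), they are not all zero, and
\begin{equation}\label{eq:sum}
\sum_{a=1}^nq(\phi_a)=b(u)\leqslant0.
\end{equation}
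So one of them, say $\phi$, satisfies $\phi\neq0$ and $q(\phi)\leqslant0$. By Lemma \ref{lem:dec}, the space $E\oplus\mathbb{C}\phi$ has dimension $k+1$, and
$$
q(v+c\phi)=q(v)+|c|^2q(\phi)\leqslant0\qquad\forall\,v\in E,\ c\in\mathbb{C}.
$$
Therefore $\lambda_{k+1}\leqslant t$.

Now suppose $\lambda_{k+1}=t$. Then $q\geqslant0$ on $E^\circ$, since otherwise $q$ would be negative definite on a space of dimension $k+1$. By \eqref{eq:sum}, $q(\phi_a)=0$ for all $a$. The Cauchy--Schwarz inequality on $E^\circ$ gives $q(\phi_a,\psi)=0$ for $\psi\in E^\circ$. The same holds for $\psi\in E$, and hence for all $\psi\in H^1_0$. Thus $(\Delta+t)Bu=0$ in the sense of distributions in $\Omega$, and $B$ commutes with $\Delta+t$.
\end{proof}

\subsection{Structure of the projected derivatives}

We identify $E$ with $\mathbb{C}^k$ through the basis $u_1,\dots,u_k$ of \eqref{eq:Pi}, and write $K(\xi):=\sum_j\xi_jK_j$. For $g\in O(d)$ with $g\Omega=\Omega$, put $(T_g\phi)(x):=\phi(g^{-1}x)$.

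\begin{lemma}\label{lem:K}
\begin{enumerate}
\item The matrices $K_1,\dots,K_d$ are real and skew-symmetric.
\item Suppose $\lambda_{k+1}>\Lambda_k$. Let $g\in O(d)$ satisfy $g\Omega=\Omega$. Then $T_gE=E$, and on $E$,
$$
T_gK(\xi)T_g^{-1}=K(g\xi)\qquad\forall\,\xi\in\mathbb{R}^d.
$$
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eq:Pi}, the $(a,c)$ entry of $K_j$ is $-q(\partial_ju_c,u_a)$, which is real. By Lemma \ref{lem:red}(3), it changes sign when $a$ and $c$ are exchanged.

For the second item, Lemma \ref{lem:dec} with $k+1$ in place of $k$ gives $\Lambda_{k+1}>\lambda_{k+1}>\Lambda_k$. So $E$ is a sum of complete eigenspaces of the buckling problem, and it is invariant under $T_g$. Since $T_g$ preserves $q$, it commutes with $\Pi$. Finally, $T_g(\xi\cdot\nabla u)=(g\xi)\cdot\nabla(T_gu)$ by the chain rule.
\end{proof}

\section{Payne's inequality in two dimensions}\label{sec:plane}

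\begin{theorem}\label{thm:plane}
Let $\Omega\subset\mathbb{R}^2$ be a bounded open set, and let $k$ be odd. Then
$$
\lambda_{k+1}\leqslant\Lambda_k.
$$
If equality holds, there is a nonzero $u\in H^2_0(\Omega)$ such that $\Delta u+\Lambda_ku$ is holomorphic in $\Omega$.
\end{theorem}

\begin{proof}
Take $B=\partial_1+i\partial_2$, so that $M_B=K_1+iK_2$. By Lemma \ref{lem:K}(1), this complex $k\times k$ matrix satisfies $M_B^{T}=-M_B$, where $T$ denotes transposition without conjugation. Hence
$$
\det M_B=(-1)^k\det M_B=-\det M_B,
$$
and $M_B$ is singular. Both assertions now follow from Theorem \ref{thm:abs}, because a distribution annihilated by $\partial_1+i\partial_2$ is holomorphic.
\end{proof}

\begin{corollary}
Let $\Omega\subset\mathbb{R}^2$ be a bounded simply connected Lipschitz domain, and let $\nu_1\leqslant\nu_2\leqslant\cdots$ be the eigenvalues of the Stokes operator with no-slip boundary condition. Then $\lambda_{k+1}\leqslant\nu_k$ for odd $k$.
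\end{corollary}

\begin{proof}
The map $u\mapsto w=(\partial_2u,-\partial_1u)$ takes $H^2_0$ bijectively onto the divergence free fields in $(H^1_0)^2$; see \cite[Chapter I]{GR}. It satisfies $\|w\|=\|\nabla u\|$ and $\|\nabla w\|=\|\Delta u\|$. Hence $\nu_k=\Lambda_k$.
\end{proof}

For odd $k$ on these domains, this improves the inequality $\lambda_k<\nu_k$ of Kelliher \cite{Kelliher}.

\begin{remark}
Theorem \ref{thm:plane} is sharp for every odd $k$. Let $j_{m,1}$ be the first positive zero of the Bessel function $J_m$. On the unit disk, $\Lambda_1=\lambda_2=j_{1,1}^2$. So on a union of $k$ disjoint unit disks, $\Lambda_k=\lambda_{k+1}=j_{1,1}^2$. A single disk also gives equality for $k=3$, where $\Lambda_3=\lambda_4=j_{2,1}^2$.
\end{remark}

\begin{remark}\label{rem:even}
If \eqref{eq:payne} fails for an even $k$ in the plane, then Theorem \ref{thm:plane} gives
$$
\lambda_k\leqslant\Lambda_{k-1}\leqslant\Lambda_k<\lambda_{k+1}.
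$$
This cannot be excluded by the identities of Lemma \ref{lem:red} alone. On the interval $(0,1)$ one has $\Lambda_{2j}=4x_j^2$, where $x_j\in(j\pi,j\pi+\pi/2)$ solves $\tan x=x$. Therefore $\Lambda_{2j}<(2j+1)^2\pi^2=\lambda_{2j+1}$. On the flat cylinder $(0,1)\times(\mathbb{R}/\varepsilon\mathbb{Z})$, the modes which are not constant in the second variable have eigenvalues at least $(2\pi/\varepsilon)^2$ in both problems. For fixed $j$ and small $\varepsilon$, the inequality \eqref{eq:payne} thus fails on the cylinder for $k=2j$. Yet Lemma \ref{lem:red} and the proof of Theorem \ref{thm:plane} remain valid there. A proof for even $k$ has to use a property of the plane which the cylinder lacks.
\end{remark}

\section{Payne's inequality on symmetric sets}\label{sec:sym}

Every isometry which preserves $\Omega$ fixes its centroid. We take the centroid as the origin, so that the symmetries of $\Omega$ belong to $O(d)$.

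\subsection{Symmetries without a fixed direction}

The following lemma is a finite dimensional version of the trace computation behind the Lefschetz formula of Atiyah and Bott \cite{AB}.

\begin{lemma}\label{lem:trace}
Suppose $\lambda_{k+1}>\Lambda_k$. If $g\in O(d)$ satisfies $g\Omega=\Omega$ and $\det(I-g)\neq0$, then $\tr(T_g|_E)=0$.
\end{lemma}

\begin{proof}
Let $B$ be the operator of Example \ref{ex:B}(2). The map $g$ acts on $U$ and on $U'$ by its exterior powers, and $gB(\xi)g^{-1}=B(g\xi)$. The expression
$$
M_B=\sum_{j=1}^dK(e_j)\otimes B(e_j)
$$
does not depend on the orthonormal basis $e_1,\dots,e_d$ of $\mathbb{R}^d$. By Lemma \ref{lem:K}(2), it follows that
$$
(T_g\otimes g|_{U'})\,M_B=M_B\,(T_g\otimes g|_U).
$$
By Theorem \ref{thm:abs}, $M_B$ is invertible. So $T_g\otimes g|_U$ and $T_g\otimes g|_{U'}$ have the same trace, that is,
$$
0=\tr(T_g|_E)\,\big(\tr g|_U-\tr g|_{U'}\big)=\tr(T_g|_E)\,\det(I-g).\qedhere
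$$
\end{proof}

\begin{theorem}\label{thm:group}
Let $\Omega\subset\mathbb{R}^d$ be a bounded open set.
\begin{enumerate}
\item Suppose $\Omega$ is invariant under a finite group $G\subset O(d)$ in which no element other than $I$ has the eigenvalue $1$. Then $\lambda_{k+1}\leqslant\Lambda_k$ whenever $k$ is not a multiple of $|G|$.
\item Suppose $e^{\theta A}\Omega=\Omega$ for all $\theta\in\mathbb{R}$, where $A$ is an invertible real skew-symmetric matrix. Then $\lambda_{k+1}\leqslant\Lambda_k$ for every $k$.
\end{enumerate}
\end{theorem}

\begin{proof}
Suppose $\lambda_{k+1}>\Lambda_k$. In the first case, $|G|^{-1}\sum_{g\in G}T_g$ is a projection on $E$. By Lemma \ref{lem:trace} its trace is $k/|G|$, which must be an integer.

In the second case, $\det(I-e^{\theta A})\neq0$ for small $\theta\neq0$. For these $\theta$, the trace of $T_{e^{\theta A}}$ on $E$ vanishes. But this trace is continuous in $\theta$ and equals $k$ at $\theta=0$, a contradiction.
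\end{proof}

The second item applies to every bounded open set in $\mathbb{C}^n$ which is invariant under $z\mapsto e^{i\theta}z$. In the plane, the first item can be combined with Theorem \ref{thm:plane}. If $\Omega$ is invariant under the rotation by $2\pi/m$, then \eqref{eq:payne} holds unless $k$ is a common multiple of $2$ and $m$.

\subsection{Three dimensional sets}

A reflection has $\det(I-g)=0$, so Lemma \ref{lem:trace} does not apply to it. In three dimensions, the trace can be replaced by a signature.

\begin{theorem}\label{thm:three}
Let $\Omega\subset\mathbb{R}^3$ be a bounded open set which is invariant under an orientation reversing isometry. Then $\lambda_{k+1}\leqslant\Lambda_k$ for every odd $k$.
\end{theorem}

\begin{proof}
Suppose $\lambda_{k+1}>\Lambda_k$. We show that $k$ is even. Let $B$ be the operator of Example \ref{ex:B}(3), and put
$$
H:=iM_B=\sum_{j=1}^3(iK_j)\otimes\sigma_j.
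$$
By Lemma \ref{lem:K}(1), $H$ is Hermitian on $\mathbb{C}^k\otimes\mathbb{C}^2$. By Theorem \ref{thm:abs}, it is invertible.

Write the isometry as $g=-R$ with $R\in SO(3)$. Choose $W\in SU(2)$ with $WB(\xi)W^{-1}=B(R\xi)$ for all $\xi$. By Lemma \ref{lem:K}(2),
$$
(T_g\otimes W)\,H\,(T_g\otimes W)^{-1}=\sum_{j=1}^3iK(-Re_j)\otimes B(Re_j)=-H.
$$
So $H$ has exactly $k$ positive and $k$ negative eigenvalues, counted with multiplicity.

On the other hand, every eigenvalue of $H$ has even multiplicity, by the argument for Kramers' degeneracy. Define the conjugate linear map $\Theta w:=(I\otimes\sigma_2)\bar w$. The identities
$$
\sigma_2\overline{\sigma_2}=-I,\qquad \sigma_2\overline{\sigma_j}\sigma_2=-\sigma_j,\qquad \overline{iK_j}=-iK_j
$$
give $\Theta^2=-I$ and $\Theta H=H\Theta$. The eigenvalues of $H$ are real, so $\Theta$ preserves each eigenspace. In a basis of an eigenspace of dimension $n$, we have $\Theta w=C\bar w$ with $C\overline{C}=-I$. Then $|\det C|^2=(-1)^n$, and $n$ is even. Hence the number $k$ of positive eigenvalues is even.
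\end{proof}

In particular, the theorem covers all bodies of revolution and all right prisms.

\section{The clamped plate and the free plate}\label{sec:free}

In this section, $\Omega\subset\mathbb{R}^d$ is a bounded Lipschitz domain, $d\geqslant2$, and functions are real valued. Let $\Gamma_k$ and $\mu_k$ be the $k$-th min-max values of $\|\nabla^2u\|^2/\|u\|^2$ over $H^2_0(\Omega)$ and over $H^2(\Omega)$, respectively. Here $\nabla^2u$ is the Hessian. These are the eigenvalues of $\Delta^2$ with Dirichlet and with natural boundary conditions. The affine functions give $\mu_1=\dots=\mu_{d+1}=0$.

Following Filonov \cite{Filonov}, as in \cite{Provenzano,Lotoreichik}, we add explicit solutions to the clamped eigenfunctions. We take the solutions of a reduced, second order system,
\begin{equation}\label{eq:ridge}
\nabla^2v=-(\omega\otimes\omega)\,v,\qquad \omega\in\mathbb{R}^d.
\end{equation}
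As in Section \ref{sec:abs}, a failure of the inequality makes a projection injective on the trial functions. The Borsuk--Ulam theorem was used at this point in \cite{Lotoreichik}. The new step is to compare the degrees of an even and an odd map, which gains one more index.

\begin{theorem}\label{thm:free}
For every $k\geqslant1$, we have $\mu_{k+d+1}\leqslant\Gamma_k$.
\end{theorem}

\begin{proof}
Put $\tau:=\Gamma_k$, and define on $H^2(\Omega)$ the form
$$
p(u,v):=(\nabla^2u,\nabla^2v)-\tau(u,v),\qquad p(u):=p(u,u).
$$
Let $Z$ be the span of the first $k$ clamped eigenfunctions, so that $p\leqslant0$ on $Z$. Let $\Sigma$ be the sphere $\{\omega\in\mathbb{R}^d:|\omega|^4=\tau\}$. For $\omega\in\Sigma$, put
$$
V_\omega:=\operatorname{span}\{\cos(\omega\cdot x),\ \sin(\omega\cdot x)\}.
$$
Every $v\in V_\omega$ satisfies \eqref{eq:ridge}. Hence $|\nabla^2v|^2=\tau v^2$ pointwise, and $p(v)=0$. Also $\Delta^2v=\tau v$, so $p(v,u)=0$ for all $u\in H^2_0$. Finally, $\Delta v+|\omega|^2v=0$, so $V_\omega\cap H^2_0=\{0\}$ by Lemma \ref{lem:red}(2). Thus $Z\oplus V_\omega$ has dimension $k+2$, and $p\leqslant0$ on it.

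Suppose $\mu_{k+d+1}>\tau$. Let $F$ be the span of the first $k+d$ eigenfunctions of the free plate, and let $\Pi_F$ be the $L^2$ projection onto $F$. Then $p(\phi)>0$ whenever $0\neq\phi\in H^2(\Omega)$ and $\Pi_F\phi=0$. Consequently, $\Pi_F$ is injective on $Z\oplus V_\omega$ for each $\omega\in\Sigma$.

Let $N$ be the $L^2$ orthogonal complement of $\Pi_FZ$ in $F$. It has dimension $d$. With $\Pi_N$ the $L^2$ projection onto $N$, define
$$
c(\omega):=\Pi_N\cos(\omega\cdot x),\qquad s(\omega):=\Pi_N\sin(\omega\cdot x).
$$
If $v\in V_\omega$ and $\Pi_Nv=0$, then $\Pi_Fv\in\Pi_FZ$, and the injectivity gives $v=0$. So $c(\omega)$ and $s(\omega)$ are linearly independent for every $\omega\in\Sigma$.

It follows that $c/\|c\|$ and $s/\|s\|$ are smooth maps from $\Sigma$ to the unit sphere of $N$. They are homotopic, by normalising $c\cos\theta+s\sin\theta$ for $0\leqslant\theta\leqslant\pi/2$. Both spheres have dimension $d-1$. The map $s/\|s\|$ is odd, so it has odd degree by Borsuk's theorem \cite[Proposition 2B.6]{Hatcher}. The map $c/\|c\|$ is even. The preimages of a regular value therefore come in antipodal pairs, and its degree is even. This contradiction proves the theorem.
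\end{proof}

\section{Concluding remarks}\label{sec:con}

Order reduction was designed in \cite{Zhang} to construct stable discretisations. Here the same kind of projected decomposition serves as an obstruction. Payne's inequality at the index $k$ follows as soon as \eqref{eq:dec} fails for one reducing operator. This is a question about $d$ real skew-symmetric matrices of size $k$, and the regularity of the boundary plays no part in it.

Only the Fourier symbols of the two forms enter Lemma \ref{lem:red}. Both symbols may be multiplied by $|\xi|^{2m}$, with $H^1_0$ and $H^2_0$ replaced by $H^{m+1}_0$ and $H^{m+2}_0$. Let $\Lambda^{(m)}_k$ denote the eigenvalues of $(-\Delta)^{m+1}u=\Lambda(-\Delta)^mu$ on $H^{m+1}_0$. The same proofs then give $\Lambda^{(m)}_{k+1}\leqslant\Lambda^{(m+1)}_k$ for every $m\geqslant0$, in all the cases of Theorems \ref{thm:plane}, \ref{thm:group} and \ref{thm:three}.

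Two cases of Payne's conjecture are left open: even $k$ on general planar sets, and $k\geqslant2$ on general sets in dimension $d\geqslant3$. The smallest open planar case is $\lambda_3\leqslant\Lambda_2$.

\end{document}
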